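\documentclass[11pt]{amsproc}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Near-Ramanujan towers in every dimension]{Near-Ramanujan towers of hyperbolic manifolds\\ in every dimension}
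\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, and let $\epsilon>0$. We show that some finite cover of $M$ carries an infinite tower of covers with no new Laplace eigenvalue below $(n-1)^2/4-\epsilon$. The constant $(n-1)^2/4$ is optimal. For $n\geq 4$, principal congruence covers cannot do better than $n-2$.

The corresponding optimal bound holds for any finite set of elements of the group algebra. In particular, there are infinite towers of $(120,12,5,2)$-regular expander graphs whose new eigenvalues exceed the spectral radius of the universal cover by at most $\epsilon$. The covers come from random affine actions over finite fields of characteristic two.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Conder, Lubotzky, Schillewaert and Thilmany \cite{CLST} constructed highly regular expanders as congruence quotients of Wythoffian polytopes. Their leading example is the honeycomb $\{3,3,3,5\}$ in hyperbolic $4$-space. Its quotients are triangulated closed hyperbolic manifolds whose $1$-skeleta are $(120,12,5,2)$-regular: cliques of size $1,2,3,4$ have $120,12,5,2$ common neighbours respectively. The expansion is obtained from superapproximation, which gives a spectral gap but does not say how large it is.

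This paper is about how large the gap can be made. The universal cover sets a limit. Along any sequence of closed hyperbolic $n$-manifolds of growing diameter, the $k$th Laplace eigenvalue is at most $(n-1)^2/4+o(1)$ for each fixed $k$ \cite{Cheng}, and there is a similar bound for graphs \cite{Greenberg}. For quotients of trees, the limit is approached by random graphs and random lifts \cite{Friedman,BC}. For surfaces, it is approached by the work of Hide and Magee \cite{HM} and of Louder and Magee \cite{LM}. In higher dimensions, Magee and Thomas \cite{MT} obtained optimal bounds for unitary representations, that is, for flat bundles, and the question for covers is recorded as open in \cite{vH}.

From dimension $4$ on there is an additional obstacle. A totally geodesic hypersurface with a wide collar forces an eigenvalue below $n-2+o(1)$, and congruence covers contain many such hypersurfaces (see \cite{BLS} and \S\ref{subsec:congruence}). So the quotients used in \cite{CLST} are not optimal, and no progress on the Ramanujan conjectures could make them so. Our main theorem shows that other covers overcome this obstacle in every dimension. Lattices of simplest type are defined in \S\ref{subsec:lattices}, and $\lambda$ denotes the regular representation.

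\begin{theorem}\label{thm:main}
Let $n\geq 2$, and let $\Lambda_0<\Isom(\HH^n)$ be a cocompact arithmetic lattice of simplest type. Let $\epsilon>0$, and let $\mathcal A$ be a finite subset of $\C[\Lambda_0]$. Then there is an infinite, strictly decreasing chain $\Gamma_0>\Gamma_1>\cdots$ of torsion-free subgroups of finite index in $\Lambda_0$ with the following properties, for every $k\geq 1$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The Laplacians of $\Gamma_k\backslash\HH^n$ and $\Gamma_0\backslash\HH^n$ have the same eigenvalues, with the same multiplicities, in the interval $[0,(n-1)^2/4-\epsilon]$.
\item The representation $\pi_k$ of $\Lambda_0$ on $\ell^2(\Lambda_0/\Gamma_k)\ominus\ell^2(\Lambda_0/\Gamma_0)$ satisfies
\[
\|\pi_k(a)\|\leq\|\lambda(a)\|+\epsilon\qquad\text{for all }a\in\mathcal A.
\]
\end{enumerate}
\end{theorem}

Thus the bound of \cite{Cheng} is sharp in every dimension, in the limit of large $k$.

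\begin{corollary}\label{cor:manifolds}
For every $n\geq2$ and $\epsilon>0$, there are an integer $k$ and closed hyperbolic $n$-manifolds of arbitrarily large volume whose $k$th Laplace eigenvalue exceeds $(n-1)^2/4-\epsilon$.
\end{corollary}

For the graphs of \cite{CLST} we obtain the following.

\begin{corollary}\label{cor:graphs}
Let $X$ be the $1$-skeleton of $\{3,3,3,5\}$, and let $\rho(X)<120$ be the norm of its adjacency operator. For every $\epsilon>0$ there is an infinite tower $X_0\leftarrow X_1\leftarrow\cdots$ of finite quotients of $X$, forming a family of $(120,12,5,2)$-regular expanders with connected links, in which every eigenvalue not inherited from $X_0$ has absolute value at most $\rho(X)+\epsilon$.
\end{corollary}

One limitation should be stated at once. The base $\Gamma_0$ depends on $\epsilon$, and we do not control its own small eigenvalues. So we do not obtain manifolds whose \emph{first} nonzero eigenvalue tends to $(n-1)^2/4$; see \S\ref{subsec:problems}.

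\medskip

The covers come from actions on finite vector spaces by affine maps, as in Margulis's first expanders \cite{Margulis}. The translation part is a random cocycle supported on geodesic hypersurfaces, in the manner of the bending cocycles of Johnson and Millson \cite{JM}. For this the hypersurface groups must fix many vectors. They must not fix a linear form, since that would produce small eigenvalues. The geometric representation is self-dual and cannot meet both demands. We build a representation which does, in characteristic two, from transvections modelled on the reflections of Tits and Vinberg.

The random action has too few parameters for a direct use of the trace method. Instead we first show, by counting short words as in \cite{SX,BG}, that large eigenvalues are rare. We then remove them in a bounded number of rounds, each of which divides their number by a fixed power of the size of the field.

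\subsection{Outline}
In \S\ref{sec:walls} we choose a system of coloured hyperplanes, and in \S\ref{sec:weights} we prove a counting lemma for paths whose crossings can be predicted. The linear representation is constructed in \S\ref{sec:linear}, and the random affine action is analysed in \S\ref{sec:affine}. The proofs of the results above are completed in \S\ref{sec:proof}. We end with a comparison with congruence covers and two problems in \S\ref{sec:remarks}.

\section{Arithmetic lattices and their walls}\label{sec:walls}

\subsection{Lattices of simplest type}\label{subsec:lattices}
Let $K\subset\mathbb R$ be a totally real number field with ring of integers $\cO$. Let $B$ be an $\cO$-valued symmetric bilinear form on $\cO^{n+1}$ of signature $(n,1)$, anisotropic over $K$, whose other Galois conjugates are positive definite. The group $\Orth^+_B(\cO)$ is a cocompact lattice in $\Isom(\HH^n)$. The \emph{cocompact arithmetic lattices of simplest type} are the lattices commensurable with such groups.

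Fix one of them, $\Lambda_0$. Given a base point $o$, write $|\gamma|=d(o,\gamma o)$. For a subgroup $\Lambda'$ of $\Orth^+_B(\cO)$, let $\Lambda'(q)$ be the kernel in $\Lambda'$ of reduction modulo $q$. We use four known results.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item\label{K:sep} Quasiconvex subgroups of such a lattice are separable \cite{BHW}. Hence every product of finitely many quasiconvex subgroups is closed in the profinite topology \cite{Minasyan}.
\item\label{K:super} If $\Lambda'$ has finite index in $\Orth^+_B(\cO)$, then the Cayley graphs of $\Lambda'/\Lambda'(q)$, for $q$ prime and a fixed generating set of $\Lambda'$, are expanders \cite{SGV}. In particular they have diameter $O(\log q)$.
\item\label{K:RD} There is $C$ such that $\|\lambda(a)\|\leq C(1+R)^C\|a\|_2$ for all $a\in\C[\Lambda_0]$ supported on $\{|\gamma|\leq R\}$ \cite{dlH}.
\item\label{K:Ancona} Let $\mu\geq0$ be a symmetric function on $\Lambda_0$ whose support is finite and generates, with $\|\lambda(\mu)\|<1$. Then $G=\sum_{i\geq0}\mu^{*i}$ satisfies Ancona's inequalities: for every $D$ there is $C$ such that $C^{-1}\leq G(ab)/(G(a)G(b))\leq C$ whenever $|a|+|b|\leq|ab|+D$ \cite{Ancona}, \cite[\S27]{Woess}.
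\end{enumerate}
The letter $C$ denotes constants which may depend on the objects fixed so far, but not on those still to be chosen. Segments are geodesic, and a segment \emph{crosses} a hyperplane if it meets it transversally.

\subsection{Colours and walls}
A \emph{linear colour} is a pair $(f,g)$ with $1\leq f\leq n$ and $1\leq g\leq 2n^2$, and $f$ is called its \emph{palette}. A \emph{translation colour} is a set of at most $2n$ linear colours. Number all colours $c=1,2,\dots$, and fix a prime $q_0$ larger than their number. Any $n+1$ of the vectors $z_c=(1,c,\dots,c^n)$ are linearly independent modulo $q_0$. Let
\[
\Lambda=(\Lambda_0\cap\Orth^+_B(\cO))(q_0).
\]
This group is torsion-free.

The vectors $z\in\cO^{n+1}$ with $z\equiv z_c \pmod{q_0}$ are dense in projective space. So every segment of length $1$ crosses, at an interior point, a hyperplane $z^\perp$ with such a normal. This is an open condition, and the space of these segments is compact modulo $\Lambda$. We can therefore choose finitely many $\Lambda$-orbits of such hyperplanes, the \emph{walls of colour $c$}, so that
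\begin{equation}\label{eq:filling}
\text{every segment of length $1$ crosses a wall of every colour.}
\end{equation}
We speak of linear walls and translation walls according to the colour. The walls form a locally finite family, because their normals are integral and have bounded Galois conjugates. Hence the stabiliser of a wall acts cocompactly on it, and a segment of length $t$ meets at most $C(1+t)$ walls. We choose $o$ on no wall.

For a prime $q$, put $r(q)=\lfloor\frac14\log q\rfloor$.

\begin{lemma}\label{lem:collar}
If $q$ is large, then a ball of radius $r(q)$ meets at most one wall in each $\Lambda(q)$-orbit.
\end{lemma}
\begin{proof}
Let $z$ be the chosen normal of a wall, so that $B(z,z)$ lies in a fixed finite set. For $\gamma\in\Lambda(q)$, the number $x=B(z,\gamma z)-B(z,z)$ lies in $q\cO$, and its other conjugates are bounded by the Cauchy--Schwarz inequality. So $x=0$ or $|x|\geq q/C$. In the first case $\gamma z-z$ is isotropic, hence zero. In the second, the distance between $z^\perp$ and $\gamma z^\perp$ is at least $\log q-C$.
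\end{proof}

A wall \emph{follows} a segment $\sigma$ if $\sigma$ lies in its $3$-neighbourhood. Let $\Sigma(\sigma)$ be the set of colours of the walls which follow $\sigma$.

\begin{lemma}\label{lem:follow}
There is $b$ such that every segment of length $b$ has a subsegment $\sigma$, of some length $l\geq20$, with the following properties: $|\Sigma(\sigma)|\leq n-1$, and $\Sigma(\sigma')=\Sigma(\sigma)$ for every subsegment $\sigma'\subset\sigma$ of length $l/20$.
\end{lemma}
\begin{proof}
Any $n$ walls of distinct colours have independent normals. The line orthogonal to these normals is defined over $K$, so it is not isotropic. Hence the walls have no common point at infinity, and the intersection of their $3$-neighbourhoods is bounded. Up to $\Lambda$, only finitely many such intersections are nonempty. So there is $l_0\geq1$ such that $|\Sigma(\sigma)|\leq n-1$ for all $\sigma$ of length at least $l_0$.

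Take $b=20^nl_0$. As long as the second property fails, pass to a subsegment $\sigma'$ for which it fails. This enlarges $\Sigma$, so it happens at most $n-1$ times.
\end{proof}

\subsection{Classes and supports}
A \emph{chain} is a sequence of at most five walls, each meeting the next. It \emph{avoids} a set $\Sigma$ of colours if none of its walls has a colour in $\Sigma$.

Fix walls $w,w'$ and a set $\Sigma$, and consider the set of $\gamma\in\Lambda$ for which a chain avoiding $\Sigma$ leads from $w$ to $\gamma w'$. The stabiliser of a wall has finitely many orbits on the walls which meet it. So this set is a finite union of sets of the form $\Stab(H_1)\cdots\Stab(H_k)\gamma_0$, and by \ref{K:sep} it is profinitely closed. Up to $\Lambda$ there are finitely many pairs of walls at distance at most $b$. Hence there is a normal subgroup $\Lambda_1$ of finite index in $\Lambda$ with the following property.
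\begin{itemize}
\item[($*$)] If $d(w,w')\leq b$ and no chain avoiding $\Sigma$ leads from $w$ to $w'$, then no chain avoiding $\Sigma$ leads from $w$ to a wall in $\Lambda_1w'$.
\end{itemize}

A \emph{class} is a $\Lambda_1$-orbit of walls, and $[w]$ is the class of $w$. Write $i\sim j$ if some wall in the class $i$ meets some wall in the class $j$. This relation is reflexive. Let $w$ be a linear wall with colour $c$ and palette $f$. Its \emph{support} $S(w)$ is the set of classes $j$ of palette $f$ such that
\begin{itemize}
\item $j\not\sim[w]$, and
\item there is no class $i$ with $[w]\sim i\sim j$ whose colour is a translation colour containing $c$.
\end{itemize}

\begin{proposition}\label{prop:cover}
For every segment of length $b$ there is a set $\Sigma$ of at most $n-1$ colours with the following property. For each palette $f$, the segment crosses three walls $w_f^-,w_f,w_f^+$, at distinct points and in this order, such that:
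\begin{enumerate}[label=(\roman*)]
\item they have a common colour $c_f\notin\Sigma$, of palette $f$;
\item each of the sets $S(w_f)\cup S(w_f^-)$ and $S(w_f)\cup S(w_f^+)$ contains all classes of palette $f$ whose colour is not in $\Sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\sigma$ and $l$ from Lemma \ref{lem:follow}, and put $\Sigma=\Sigma(\sigma)$. At most $2n(n-1)$ linear colours belong to $\Sigma$ or to a translation colour in $\Sigma$. Choose $c_f$ of palette $f$ different from these. By \eqref{eq:filling}, choose walls $w_f^-,w_f,w_f^+$ of colour $c_f$ which cross the initial, central and final unit subsegments of $\sigma$.

Suppose that a chain avoiding $\Sigma$ leads from $w_f$ to $w_f^\pm$. The two crossing points are at least $l/4$ apart, and they are joined by a path made of at most five segments, each in a wall of the chain. Triangles in $\HH^n$ are $1$-thin, so the part of $\sigma$ between these points lies within distance $3$ of that path. Neighbourhoods of walls are convex. Hence one wall of the chain follows a subsegment of length $l/20$, and its colour lies in $\Sigma$, which is absurd. So there is no such chain.

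Now let $j$ be a class of palette $f$ whose colour is not in $\Sigma$, and suppose that $j\notin S(w_f)\cup S(w_f^\pm)$. Then $j$ is related to each of $[w_f]$ and $[w_f^\pm]$, either directly or through a class whose colour contains $c_f$. Such a colour is not in $\Sigma$. These relations lift to a chain avoiding $\Sigma$ from $w_f$ to a wall in $\Lambda_1w_f^\pm$, contrary to ($*$).
\end{proof}

\section{Weights and predictable paths}\label{sec:weights}

\subsection{Weights}\label{subsec:weights}
A \emph{weight} is a positive symmetric function $\omega\in\ell^2(\Lambda)$ which satisfies Ancona's inequalities, as in \ref{K:Ancona}. We need two examples: $e^{-s|\gamma|}$ with $s>(n-1)/2$, and the restriction to $\Lambda$ of the function $G$ in \ref{K:Ancona}.

For every weight and every $L\geq1$,
\begin{equation}\label{eq:conv}
\sum_{|a|\leq L}\omega(a)\,\omega(a^{-1}\gamma)\leq CL\,\omega(\gamma).
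\end{equation}
Indeed, choose $x\in\Lambda$ with $xo$ at bounded distance from all three sides of the triangle $o,ao,\gamma o$. Then $\omega(a)\omega(a^{-1}\gamma)\leq C\omega(\gamma)\omega(x^{-1}a)^2$. Only $O(L)$ elements $x$ occur, and $\omega\in\ell^2$.

Let $r$ be large and $|\gamma|\leq mr/2$. Cut $[o,\gamma o]$ into $m$ equal parts, and move each division point to a nearest point of $\Lambda o$. This gives a \emph{broken geodesic} from $o$ to $\gamma o$, whose $m$ segments we call \emph{windows}, and a factorisation
\begin{equation}\label{eq:broken}
\gamma=a_1\cdots a_m,\qquad a_i\in\Lambda,\quad |a_i|\leq r,\qquad \omega(\gamma)\leq C^m\prod_i\omega(a_i).
\end{equation}

\subsection{The counting lemma}
The next lemma says that paths have small total weight if they keep crossing walls which can be predicted from their past or from their future.

\begin{lemma}\label{lem:predict}
For every weight $\omega$ and every $l>0$ there is $C$ with the following property. Let $r,N\geq1$, and let $\cS$ be a set of tuples $(a_1,\dots,a_m)\in\Lambda^m$ with all $|a_i|\leq r$. Suppose given sets of at most $N$ walls
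\[
\cL_i=\cL_i(a_1,\dots,a_{i-1}),\qquad \cR_i=\cR_i(a_{i+1},\dots,a_m),
\]
such that for each tuple in $\cS$ and each $i$, every subsegment of $[o,a_io]$ of length $l$ crosses a wall in $\cL_i\cup a_i\cR_i$. Then
\[
\sum_{\cS}\ \prod_{i=1}^m\omega(a_i)\leq(CrN)^m.
\]
\end{lemma}
\begin{proof}
Fix a tuple and an index $i$, and drop the index. For a wall $H$, let $o_H$ be the projection of $o$ to $H$. If $H$ crosses $[o,ao]$, let $x_H$ be the first point of this segment within distance $1$ of $H$.

We claim that $d(x_H,o_H)\leq3$. In a right-angled triangle, the vertex of the right angle is within distance $1$ of the hypotenuse. So $o_H$ is within distance $1$ of a point $y$ of the segment, and $y$ does not precede $x_H$. The claim follows from $d(o,x_H)\geq d(o,H)-1$ and $d(o,y)\leq d(o,H)+1$.

Let $x$ be the last of the points $x_H$ with $H\in\cL$, or $x=o$ if there is none. Define $x'$ in the same way, starting from $ao$ and using $a\cR$. Suppose that $x$ precedes $x'$. By convexity, each wall in $\cL\cup a\cR$ which crosses $[x,x']$ is within distance $1$ of $x$ or of $x'$. There are boundedly many such walls, so $d(x,x')\leq C$ by hypothesis. In all cases, therefore, $x$ is within distance $C$ of $[x',ao]$.

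Write $a=a'a''$, where $a'o$ is a point of $\Lambda o$ nearest to $x$. Then $\omega(a)\leq C\omega(a')\omega(a'')$. The point $a'o$ is within distance $C$ of $o$ or of some $o_H$ with $H\in\cL$. So $a'$ lies in a set of size $CN$ determined by $\cL$. The point $(a'')^{-1}o$ is within distance $C$ of $o$ or of some segment $[o,o_H]$ with $H\in\cR$. So $a''$ lies in a set of size $CrN$ determined by $\cR$.

Summing over the pairs $(a_i',a_i'')$ in the order $i=m,\dots,1$ gives
\[
\sum_{\cS}\prod_i\omega(a_i'')^2\leq(CN\|\omega\|_2^2)^m.
\]
Summing in the opposite order gives $\sum_{\cS}\prod_i\omega(a_i')^2\leq(CrN\|\omega\|_2^2)^m$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{A linear representation in characteristic two}\label{sec:linear}

\subsection{Construction}
Let $q_2$ be a large prime, and put $\Lambda_2=\Lambda_1(q_2)$. In this section $r=r(q_2)$. Take indeterminates $t_{w,j}$, for linear walls $w$ and $j\in S(w)$, which depend on $w$ only through its $\Lambda_2$-orbit. We call them the \emph{variables of $w$}. By Lemma \ref{lem:collar}, distinct walls meeting a ball of radius $r$ have no variable in common. Let $\kk=\F_2(t)$ be the field of rational functions in all these variables.

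Let $E_f$ be the $\kk$-vector space with a basis $(e_j)$ indexed by the classes of palette $f$, and put
\[
V=E_1\otimes\cdots\otimes E_n,\qquad d=\dim V.
\]
The number $d$ does not depend on $q_2$. For a linear wall $w$ of palette $f$, define
\[
v_w=\sum_{j\in S(w)}t_{w,j}\,e_j,\qquad X_w(v)=v+e_{[w]}^*(v)\,v_w\quad(v\in E_f),
\]
and let $X_w$ act on $V$ through the factor $E_f$. If $w$ and $w'$ meet, then $[w']\notin S(w)$ and $[w]\notin S(w')$. So $X_w^2=1$, and $X_w$ commutes with $X_{w'}$ whenever $w$ meets $w'$.

For points $x,y$ on no linear wall, let $T(x,y)$ be the product of the $X_w$, in order, over the linear walls crossed by a generic path from $x$ to $y$. A generic homotopy only inserts or deletes a factor $X_w^2$, or reorders walls with a common point. So $T(x,y)$ does not depend on the path. We have $T(x,z)=T(x,y)T(y,z)$, and $T(\gamma x,\gamma y)=T(x,y)$ for $\gamma\in\Lambda_2$. Hence
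\[
\rho(\gamma)=T(o,\gamma o)
\]
is a representation of $\Lambda_2$ on $V$. Its matrix entries are polynomials of degree $O(1+|\gamma|)$.

\subsection{Fixed vectors}
Let $u$ be a translation wall of colour $h$. Let $D_{u,f}\subset E_f$ be spanned by those $e_j$ for which $j\not\sim[u]$ or the colour of $j$ belongs to $h$. Put $D_u=\bigotimes_fD_{u,f}$.

\begin{lemma}\label{lem:commute}
The maps $X_w$, for linear walls $w$ meeting $u$, preserve $D_u$ and commute on it.
\end{lemma}
\begin{proof}
It is enough to work in one factor $E_f$. If the colour of $w$ is not in $h$, then $e^*_{[w]}$ vanishes on $D_{u,f}$, so $X_w$ acts trivially there. If it is in $h$, then every $j\in S(w)$ satisfies $j\not\sim[u]$, by the definition of $S(w)$. In that case $v_w\in D_{u,f}$, and $e^*_{[w']}(v_w)=0$ for every $w'$ meeting $u$.
\end{proof}

It follows that the subspace $Y_u=T(o,x)D_u$ does not depend on the choice of $x\in u$. Clearly $Y_{\gamma u}=\rho(\gamma)Y_u$ for $\gamma\in\Lambda_2$.

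Let $\Lambda_3$ consist of those $\gamma\in\Lambda_2$ for which each $\Lambda_2$-orbit of linear walls has an even number of members separating $o$ from $\gamma o$. This is the kernel of a homomorphism to a finite group, and it does not depend on the base point. If $\gamma\in\Lambda_3$ stabilises $u$ and $x\in u$, then $T(x,\gamma x)$ is the identity on $D_u$, by Lemma \ref{lem:commute}. Therefore
\begin{equation}\label{eq:fixed}
\text{the stabiliser of $u$ in $\Lambda_3$ fixes $Y_u$ pointwise.}
\end{equation}

\begin{lemma}\label{lem:span}
Let $b_1=(b+3)d$, and suppose that $r\geq b_1$. For every segment of length $b_1$ which is not contained in a wall, the spaces $Y_u$ of the translation walls $u$ that it crosses span $V$.
\end{lemma}
\begin{proof}
Cut the segment into $d$ pieces of length $b+3$. We choose one translation wall in each piece, so that the span grows at each step until it equals $V$.

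Let $x$ be a point on no wall in the first unit of the current piece. Let $Z$ be the sum of the spaces $T(x,o)Y_{u'}$ over the walls $u'$ already chosen, and suppose that $Z\neq V$. The space $Z$ is defined over the field $\kk'$ generated by the variables of the walls crossed before $x$. So it is killed by a nonzero linear form $\phi$ with coefficients in $\kk'$.

Apply Proposition \ref{prop:cover} to the segment of length $b$ starting at $x$. The linear colours in $\Sigma$, together with $c_1,\dots,c_n$, form a translation colour $h$. Choose a wall $u$ of colour $h$ crossing the last unit of the piece. Then $T(x,o)Y_u=T_1D_u$, where $T_1$ is the product of the $X_w$ over the walls crossed between $x$ and $u$. The variables of these walls are algebraically independent over $\kk'$.

Suppose that $\phi$ kills $T_1D_u$. Then it does so for all values of these variables. In each palette, set all of them to $0$, except possibly one variable of $w_f$ or $w_f^+$, which we set to $1$. We find that $\phi$ kills each tensor $y_1\otimes\cdots\otimes y_n$ in which $y_f$ is a basis vector of $D_{u,f}$, or has the form $e_{[w]}+e_j$ with $w\in\{w_f,w_f^+\}$ and $j\in S(w)$. Here we use that $e_{[w]}\in D_{u,f}$, because $c_f\in h$. By Proposition \ref{prop:cover} and the choice of $h$, these vectors $y_f$ span $E_f$. So $\phi=0$, a contradiction. Hence $T(x,o)Y_u\not\subset Z$.
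\end{proof}

\subsection{Fixed linear forms}
In contrast, no large subgroup fixes a linear form.

\begin{proposition}\label{prop:forms}
Let $\omega$ be a weight and $\epsilon>0$. If $q_2$ is large, then there is $C$ such that, for every nonzero $\xi\in V^*$ and every $R\geq1$,
\[
\sum\{\omega(\gamma):\gamma\in\Lambda_2,\ |\gamma|\leq R,\ \xi\rho(\gamma)=\xi\}\leq Ce^{\epsilon R/2}.
\]
\end{proposition}
\begin{proof}
In this proof the implied constants do not depend on $q_2$. There are $e^{O(r)}$ orbits of linear walls under $\Lambda_2$, and a segment of length $r$ crosses at most $r'=O(r)$ walls. We first choose a family $\cJ$ of $O(r^3)$ sets of orbits such that, for every set $W$ of at most $r'$ orbits and every $y\in W$, some $J\in\cJ$ has $J\cap W=\{y\}$. A random family will do. Indeed, if each orbit is put in $J$ with probability $1/r'$, then $J$ works for a given pair $(W,y)$ with probability at least $1/(er')$, and there are $e^{O(r^2)}$ pairs.

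We may assume that $\xi$ has polynomial coefficients. For a point $x$ on no wall, put $\xi_x=\xi T(o,x)$. Let $h_J(x)$ be the degree of $\xi_x$ in the variables of the walls in $J$. Call a segment $[x,x']$, of length at most $r$ and with ends on no wall, a \emph{$(J,f)$-exit from $x$} if:
\begin{itemize}
\item it crosses exactly one wall $y$ whose orbit is in $J$, and $y$ has palette $f$;
\item before $y$ it crosses a wall $w$ of palette $f$ such that $S(y)\cup S(w)$ contains all classes of palette $f$;
\item $h_J(x')\leq h_J(x)$.
\end{itemize}

\emph{Claim.} Given $x$, $J$ and $f$, there is a list of $O(r)$ walls which contains $y$ or $w$, for every $(J,f)$-exit from $x$ and every wall $w$ as above.

For an exit, write $T(x,x')=T_1X_yT_2$, where $T_1$ comes from the walls crossed strictly before $y$. Let $\hat v\in E_f$ be the image of $v_y$ under the $f$th tensor factor of $T_1$. The invertible matrices $T_1,T_2$ do not involve the variables of $J$, and $X_y-1$ is homogeneous of degree one in them. Let $\bar\xi\neq0$ be the part of $\xi_x$ of top degree in these variables. Since $h_J(x')\leq h_J(x)$, we have $\bar\xi\,T_1(X_y-1)=0$. So $\bar\xi$ kills every decomposable tensor whose $f$th factor is $\hat v$. Consequently the vectors $\hat v$ of all the exits span a proper subspace $Z$ of $E_f$. Choose exits whose vectors form a basis of $Z$, and list all the walls they cross.

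Suppose that neither $y$ nor $w$ is listed, for some exit. By Lemma \ref{lem:collar}, the chosen basis does not involve the variables of $y$ or $w$. So $Z$ is killed by a nonzero linear form $\phi$ which does not involve them either. Regard $\hat v$ as a polynomial in these variables. Then $\phi$ kills all its coefficients, which are vectors with polynomial entries in the other variables. When the other variables are set to zero, $\hat v$ becomes
\[
X_wv_y=v_y+t_{y,[w]}\,v_w,
\]
where $[w]\in S(y)$ because $[w]\notin S(w)$. The coefficients of this polynomial include $e_j$ for all $j\in S(y)\cup S(w)$. They span $E_f$, hence so do the coefficients of $\hat v$. This contradiction proves the claim.

Let $\cL(x)$ be the union of the lists over all $J\in\cJ$ and all $f$. It has $O(r^4)$ elements. Let $[x,x']$ be a segment of length at most $r$ with ends on no wall. We show that each subsegment of length $b$ crosses a wall in $\cL(x)\cup\cL(x')$. Apply Proposition \ref{prop:cover} to the subsegment, and choose a palette $f$ with no colour in $\Sigma$. Choose $J\in\cJ$ such that $w_f$ is the only wall crossed by $[x,x']$ whose orbit is in $J$. If $h_J(x')\leq h_J(x)$, then $[x,x']$ is a $(J,f)$-exit from $x$, and $\cL(x)$ contains $w_f$ or $w_f^-$. Otherwise $[x',x]$ is an exit from $x'$, and $\cL(x')$ contains $w_f$ or $w_f^+$.

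Finally, factor each $\gamma$ in the sum as in \eqref{eq:broken}, with $m=\lceil2R/r\rceil$. Since $\gamma$ fixes $\xi$, we have $\xi_{\gamma x}=\xi_x$, so $\gamma$ carries exits to exits. In the previous paragraph we may therefore replace $\cL(x')$ by $\gamma\cL(\gamma^{-1}x')$. Thus Lemma \ref{lem:predict} applies with $l=b$ and
\[
\cL_i=(a_1\cdots a_{i-1})^{-1}\cL(a_1\cdots a_{i-1}o),\qquad
\cR_i=a_{i+1}\cdots a_m\,\cL((a_{i+1}\cdots a_m)^{-1}o).
\]
The sum is at most $O(r^5)^{\lceil 2R/r\rceil}$. This gives the result when $r$ is large.
\end{proof}

\subsection{Passing to a finite field}
Put $\kappa=1/(2nd)$.

\begin{lemma}\label{lem:special}
Let $F$ be a field of order $Q$, a sufficiently large power of $2$. The variables can be given values in $F$ so that Lemma \ref{lem:span} holds for $V_F=F^d$, and the bound of Proposition \ref{prop:forms} holds for all nonzero $\xi\in V_F^*$ and all $R\leq\kappa\log Q$.
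\end{lemma}
\begin{proof}
Up to $\Lambda_2$, Lemma \ref{lem:span} asserts that finitely many minors are nonzero. Next, consider each set of at most $d$ elements $\gamma_i\in\Lambda_2$, with $|\gamma_i|\leq\kappa\log Q$, which fix no common nonzero linear form over $\kk$. For each such set, choose a nonzero $d\times d$ minor of the block matrix $(\rho(\gamma_i)-1)_i$. There are $O(Q^{1/2})$ sets, and each minor has degree $O(\log Q)$. The product of all our minors is a nonzero polynomial of degree less than $Q$. Choose values in $F$ at which it does not vanish.

For $0\neq\xi\in V_F^*$, any $d$ elements which fix $\xi$ and have $|\gamma|\leq\kappa\log Q$ now fix a common nonzero form over $\kk$. Since $\dim V=d$, all such elements fix a common nonzero form, and Proposition \ref{prop:forms} applies.
\end{proof}

From now on, $\rho$ and $Y_u$ refer to this specialisation.

\section{Random affine actions}\label{sec:affine}

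\subsection{The model}
Let $q$ be a prime much larger than $q_2$, and put
\[
\Gamma=\Lambda_3(q),\qquad r=r(q),\qquad L=r^2/2,\qquad \cB=\{\gamma\in\Gamma:|\gamma|\leq L\}.
\]
Note that $q^C=e^{o(L)}$ as $q\to\infty$. The \emph{label} of a translation wall is its $\Gamma$-orbit. There are at most $q^C$ labels.

For one wall $u$ of each label, choose $\zeta_u\in Y_u$ uniformly and independently at random. Extend by $\zeta_{\gamma u}=\rho(\gamma)\zeta_u$ for $\gamma\in\Gamma$; this is consistent by \eqref{eq:fixed}. Let $\tau(\gamma)$ be the sum of the $\zeta_u$ over the translation walls crossed by a path from $o$ to $\gamma o$. In characteristic two this does not depend on the path, and $\tau(\gamma\gamma')=\tau(\gamma)+\rho(\gamma)\tau(\gamma')$. So $\Gamma$ acts on $V_F$ by
\[
\gamma\cdot v=\rho(\gamma)v+\tau(\gamma).
\]
Let $\ell^2_0(V_F)$ be the space of functions with sum zero. Given a finite-dimensional unitary representation $\sigma$ of $\Gamma$, let $U$ be the representation $\sigma\otimes\ell^2_0(V_F)$.

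\begin{theorem}\label{thm:random}
Let $\omega$ be a weight and $\epsilon>0$. Let $q_2$, and then $q$, be sufficiently large, and fix $\sigma$. With probability tending to $1$ as $Q\to\infty$,
\[
\Big\|\sum_{\gamma\in\cB}\phi(\gamma)U(\gamma)\Big\|\leq e^{2\epsilon L}\qquad\text{for all }\phi:\cB\to\C\text{ with }|\phi|\leq\omega.
\]
\end{theorem}

The proof occupies the rest of this section. Take $q_2$ large enough for Lemma \ref{lem:span} and Proposition \ref{prop:forms}, and put
\[
\alpha=\epsilon\kappa/5,\qquad k_0=\lceil3(d+1)/\alpha\rceil+1,\qquad \eta=\epsilon/(2k_0),\qquad p=\lceil2n/\epsilon\rceil+2.
\]
Let $\cC$ be the finite set of formal sums $\sum_{\gamma\in\cB}\phi(\gamma)\omega(\gamma)\gamma$ with $\phi(\gamma)\in\{-1,0,1\}$. We identify them with their images under $U$. The set $\cC$ is closed under adjoints.

\subsection{Large singular values are rare}
The nontrivial characters of $V_F$ form a basis of $\ell^2_0(V_F)$, indexed by the nonzero $\xi\in V_F^*$. For an operator $A$ on $\sigma\otimes\ell_0^2(V_F)$, let $\Diag(A)$ be its block diagonal part in this basis. Equivalently, $\Diag(A)$ is the average of the conjugates of $A$ by all translations of $V_F$.

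\begin{lemma}\label{lem:diag}
Let $A\in\cC$ and $\theta\geq e^{\epsilon L}$, and let $P$ be the spectral projection of $A^*A$ for $(\theta^2,\infty)$. If $q$, and then $Q$, are large, then $\|\Diag(P)\|\leq Q^{-\alpha}$.
\end{lemma}
\begin{proof}
Let $k=\lfloor\kappa\log Q/(2L)\rfloor$. We have $P\leq\theta^{-2k}(A^*A)^k$. By \eqref{eq:conv}, the coefficient of $\gamma$ in $(A^*A)^k$ has absolute value at most $(CL)^{2k}\omega(\gamma)$, and it vanishes if $|\gamma|>2kL$. The diagonal block of $U(\gamma)$ at $\xi$ vanishes unless $\xi\rho(\gamma)=\xi$. By Lemma \ref{lem:special},
\[
\|\Diag(P)\|\leq e^{-2\epsilon kL}(CL)^{2k}\cdot Ce^{\epsilon kL}\leq Ce^{-\epsilon kL/2}\leq Q^{-\alpha}.\qedhere
\]
\end{proof}

\subsection{Decomposing a product}
Fix a large number $l\geq b_1$, independent of $q$. For each $\gamma\in\cB$, fix a broken geodesic from $o$ to $\gamma o$ with $m=r$ windows, as in \S\ref{subsec:weights}. Let $W(\gamma)$ be the set of labels of the translation walls that it crosses.

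Divide each window into intervals of length $l$ and a remainder. The initial subsegment of length $b_1$ of each interval is a \emph{block} of $\gamma$. Let $J(\beta)$ be the set of labels of the translation walls crossing a block $\beta$. Call $\beta$ \emph{isolated} if no label in $J(\beta)$ occurs in another window of $\gamma$. By Lemma \ref{lem:collar}, each of these labels then occurs exactly once along the broken geodesic.

Each $\gamma$ has at most $2L/l$ blocks. There is a constant $C_0$, independent of $l$ and $q$, such that $|W(\gamma)|\leq C_0L$ and $|\bigcup_\beta J(\beta)|\leq C_0L/l$.

A product $A_1\cdots A_p$ of elements of $\cC$ is a \emph{sandwich} if there are an index $1<i<p$ and a set $J$ of labels such that:
\begin{itemize}
\item each $\gamma$ in the support of $A_i$ has an isolated block $\beta$ with $J(\beta)=J$;
\item each $\gamma$ in the support of $A_{i-1}$ or $A_{i+1}$ has $W(\gamma)\cap J=\emptyset$.
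\end{itemize}

\begin{proposition}\label{prop:decompose}
If $l$, and then $q$, are large, then every product of $p$ elements of $\cC$ can be written in $\C[\Gamma]$ as
\[
A_0+\sum_t\mu_t\Pi_t,
\]
where the sum is finite, each $\Pi_t$ is a sandwich, $\sum_t|\mu_t|\leq e^{\eta L}$, and $\|A_0\|_{\ell^1}\leq e^{2nL}$.
\end{proposition}
\begin{proof}
Expand the product as a sum over tuples $(\gamma_1,\dots,\gamma_p)\in\cB^p$. For $1<i<p$, call a block $\beta$ of $\gamma_i$ \emph{free} if it is isolated and $J(\beta)$ is disjoint from $W(\gamma_{i-1})\cup W(\gamma_{i+1})$. Let $A_0$ be the contribution of the tuples with no free block.

To bound $A_0$, fix $\gamma_1$ and $\gamma_p$, and concatenate the factorisations \eqref{eq:broken} of $\gamma_2,\dots,\gamma_{p-1}$. In each window, every subsegment of length $2l$ contains a block. So it crosses a wall whose label occurs in $W(\gamma_1)$, in $W(\gamma_p)$, in an earlier window or in a later window. The earlier factors determine the labels of the earlier windows, and the starting point of the current window modulo $\Gamma$. By Lemma \ref{lem:collar}, at most $pC_0L$ walls within distance $r$ of this point have one of those labels or a label in $W(\gamma_1)$. The same holds for the later factors and the end point, since the product of all the factors lies in $\Gamma$. By Lemma \ref{lem:predict} and \eqref{eq:broken},
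\[
\|A_0\|_{\ell^1}\leq C|\cB|^2(CrL)^{pr}\leq e^{2(n-1)L+o(L)}\leq e^{2nL}.
\]

For the other tuples, number the blocks of each element of $\cB$. Let $I(\gamma,\gamma')$ be the set of numbers of the blocks $\beta$ of $\gamma'$ for which $J(\beta)$ meets $W(\gamma)$. Partition the tuples according to the sets $I(\gamma_{j\pm1},\gamma_j)$ for $1<j<p$, the first index $i$ for which $\gamma_i$ has a free block, and the label set $J$ of its first free block. There are at most $2^{4pL/l}q^{C}$ parts.

Once the sets $I(\gamma_{j\pm1},\gamma_j)$ are prescribed, the remaining conditions concern one $\gamma_j$ at a time. We may include among them the two conditions in the definition of a sandwich, since these hold throughout the part. It remains to separate the variables in the conditions $I(\gamma_{j\pm1},\gamma_j)=I$.

Put $M=C_0L/l$. For fixed $\gamma'$ and $I$, whether $I(\gamma,\gamma')=I$ depends only on which of the at most $M$ labels in the blocks of $\gamma'$ belong to $W(\gamma)$. By inclusion and exclusion,
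\[
\mathbf 1[I(\gamma,\gamma')=I]=\sum_Zc_{\gamma'}(Z)\,\mathbf 1[Z\subset W(\gamma)],
\]
where $Z$ runs over the sets of at most $M$ labels, and $\sum_Z|c_{\gamma'}(Z)|\leq4^M$. Let $s_Z$ be independent uniform signs. The right-hand side is the expectation of
\[
\Big(\sum_{Z\subset W(\gamma)}s_Z\Big)\Big(\sum_Zs_Z\,c_{\gamma'}(Z)\Big).
\]
The first factor is a function of $\gamma$, bounded by $(el)^M$ because $|W(\gamma)|\leq lM$. The second is a function of $\gamma'$, bounded by $4^M$. A function with values in $[-1,1]$ is a convex combination of functions with values $\pm1$. So our indicator is a linear combination of products $\psi(\gamma)\psi'(\gamma')$ of such functions, with coefficients of total absolute value at most $(4el)^M$.

Substitute this for each of the fewer than $2p$ indicators. Each part becomes a combination of sandwiches, and altogether
\[
\sum_t|\mu_t|\leq2^{4pL/l}\,q^C\,(4el)^{2pC_0L/l}.
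\]
This is at most $e^{\eta L}$ when $l$, and then $q$, are large.
\end{proof}

\subsection{Removing the large singular values}
Now fix $q$ and $\sigma$. Constants may depend on them, but not on $Q$. Put
\[
\theta_k=(8e^{\eta L})^ke^{\epsilon L},\qquad x_k=Q^{d+1-k\alpha/3}\qquad(0\leq k\leq k_0).
\]

\begin{lemma}\label{lem:decouple}
With probability tending to $1$, the following holds for every sandwich and every $k\leq k_0$. Let $P$ and $P'$ be the spectral projections of $A_{i-1}^*A_{i-1}$ and $A_{i+1}A_{i+1}^*$ for $(\theta_k^2,\infty)$. Then
\[
\|PA_iP'\|_{\mathrm{HS}}^2\leq CQ^{-\alpha/2}\rank P'.
\]
\end{lemma}
\begin{proof}
Condition on the vectors $\zeta_u$ whose labels are not in $J$. This determines $P$ and $P'$. Let $\gamma$ be in the support of $A_i$. The remaining vectors enter $\tau(\gamma)$ only through the sum of the $\zeta_u$ over the walls crossing one isolated block. These $\zeta_u$ are independent and uniform in the spaces $Y_u$, which span $V_F$ by Lemma \ref{lem:special}. So their sum is uniform in $V_F$.

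Thus $U(\gamma)$ is a uniformly random translation times a fixed unitary operator $U_0$. By Lemma \ref{lem:diag},
\[
\mathbb E\,\|PU(\gamma)P'\|_{\mathrm{HS}}^2=\tr\big(\Diag(P)\,U_0P'U_0^*\big)\leq Q^{-\alpha}\rank P'.
\]
Apply Markov's inequality. The number of sandwiches, of values of $k$ and of elements $\gamma$ does not depend on $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Assume the conclusion of Lemma \ref{lem:decouple}. For $x>0$, let $s(x)$ be the largest distance, in operator norm, from an element of $\cC$ to the set of operators of rank at most $x$. So $s(x)\leq\theta$ means that each element of $\cC$ has at most $x$ singular values above $\theta$.

We prove by induction that $s(x_k)\leq\theta_k$. This holds for $k=0$, since $\dim U\leq x_0$. Suppose that it holds for $k$, and write $\theta=\theta_k$. For a sandwich, with $P$ and $P'$ as above,
\begin{align*}
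A_{i-1}A_iA_{i+1}={}&[A_{i-1}(1-P)]\,A_iA_{i+1}+A_{i-1}PA_i\,[(1-P')A_{i+1}]\\
&+A_{i-1}\,[PA_iP']\,A_{i+1}.
\end{align*}
The first two brackets have norm at most $\theta$. Since $\rank P'\leq x_k$, the third is within distance $1\leq\theta$ of an operator of rank at most $y_0=CQ^{-\alpha/2}x_k$.

Changing each factor of a product by an operator of rank at most $y$ changes the product by an operator of rank at most $y$ times the number of changed factors. So for $y\geq y_0$, every sandwich is within distance $3\theta s(y)^{p-1}$ of an operator of rank at most $3py$.

For $A\in\cC$, apply Proposition \ref{prop:decompose} to the alternating product $AA^*A\cdots$ with $p$ factors. Its singular values are the $p$th powers of those of $A$. Since $e^{2nL}\leq\theta^p$, we obtain a constant $D\geq1$ such that
\[
s(Dy)^p\leq3e^{\eta L}\theta\,s(y)^{p-1}+\theta^p\qquad(y\geq y_0).
\]
Put $\tilde s(y)=\max\{1,s(y)/(4e^{\eta L}\theta)\}$. Then $\tilde s(Dy)\leq\tilde s(y)^{1-1/p}$. The function $\tilde s$ is bounded independently of $Q$. Hence $\tilde s(D^jy_0)\leq2$ for some $j$ independent of $Q$. For large $Q$ we have $D^jy_0\leq x_{k+1}$, and so $s(x_{k+1})\leq\theta_{k+1}$. This completes the induction.

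Since $x_{k_0}<1$, every element of $\cC$ has norm at most $\theta_{k_0}=8^{k_0}e^{3\epsilon L/2}$. By convexity, applied to the real and imaginary parts of $\phi$, the norm in the theorem is at most $2\theta_{k_0}$. This is at most $e^{2\epsilon L}$ when $q$ is large.
\end{proof}

\section{From affine actions to towers}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
We apply Theorem \ref{thm:random} to finitely many weights at once, with a small parameter $\epsilon'$ in place of $\epsilon$. By \ref{K:super}, each coset of $\Gamma$ in $\Lambda_0$ has a representative $x$ with $|x|\leq C\log q$. In particular the Dirichlet domain $\Omega$ of $\Gamma$ at $o$ has radius $R_0\leq C\log q$. We may assume that $\epsilon<(n-1)^2/4$.

\smallskip
\emph{The Laplacian.} Put $\delta=(n-1)/2$, and use the weight $e^{-(\delta+\epsilon')|\gamma|}$. Theorem \ref{thm:random} gives
\[
\Big\|\sum_{\gamma\in Z}U(\gamma)\Big\|\leq e^{(\delta+3\epsilon')L}\qquad\text{for every }Z\subset\cB.
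\]
Let $\Phi\neq0$ be a function from $\HH^n$ to the space of $U$, with $\Phi(\gamma x)=U(\gamma)\Phi(x)$, which is a Laplace eigenfunction with eigenvalue $s(2\delta-s)$ for some $s\in(\delta,2\delta]$. The mean of $\Phi$ over the sphere of radius $t$ about $x$ is $\varphi_s(t)\Phi(x)$, where
\[
\varphi_s(t)=\int_{S^{n-1}}(\cosh t-y_1\sinh t)^{-s}\,dy\geq C^{-1}e^{(s-2\delta)t}.
\]
The inequality comes from the cap of radius $e^{-t}$ about $y_1=1$. Put $R=L-2R_0$, and choose $x\in\Omega$ at which $\|\Phi\|$ is largest. Integration over the ball of radius $R$ about $x$ gives
\[
C^{-1}e^{sR}\|\Phi(x)\|\leq\Big\|\int_\Omega\ \sum_{\gamma:\,d(x,\gamma y)\leq R}U(\gamma)\Phi(y)\,dy\Big\|\leq q^Ce^{(\delta+3\epsilon')L}\|\Phi(x)\|.
\]
So $s\leq\delta+4\epsilon'$ if $q$ is large. For small $\epsilon'$, the Laplacian twisted by $U$ therefore has no eigenvalue in $[0,\delta^2-\epsilon]$. In particular, $U$ has no nonzero invariant vector.

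\smallskip
\emph{The group algebra.} As in \cite{LM}, we use rapid decay and high powers. Let $a\in\mathcal A$, and rescale it so that $\|\lambda(a)\|+\epsilon$ becomes $1$. Then $\|\lambda(a)\|<1$. Let $\pi$ be the representation of $\Lambda_0$ induced from $U$. We show that $\|\pi(a)\|\leq1$.

By \ref{K:RD}, some power $a_1=(a^*a)^j$ satisfies $\|\lambda(|a_1|)\|<1/4$, where $|a_1|$ is the pointwise absolute value. Let $\mu$ be $2|a_1|$ plus a small multiple of the indicator of a finite symmetric generating set, so that $\|\lambda(\mu)\|<1$. Let $G$ be as in \ref{K:Ancona}. Then $|a_1^N|\leq2^{-N}G$ for all $N$. We use the weight $G|_\Lambda$.

Suppose that $a_1$ is supported on $\{|\gamma|\leq D\}$ with $D\geq1$. Take $\epsilon'\leq1/(8D)$ and $N=\lfloor L/(2D)\rfloor$. The operator $\pi(a_1^N)$ is a block matrix indexed by the coset representatives $x,y$, with blocks
\[
\sum_{\gamma\in\Gamma}a_1^N(x\gamma y^{-1})U(\gamma).
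\]
Only elements of $\cB$ contribute. Multiplying the argument of $G$ by a generator changes its value by a bounded factor, so $G(x\gamma y^{-1})\leq q^CG(\gamma)$. By Theorem \ref{thm:random},
\[
\|\pi(a)\|^{2jN}\leq q^C2^{-N}e^{2\epsilon'L}\leq1
\]
for large $q$, as required.

\smallskip
\emph{The tower.} The choices of $q_2$ and $q$ did not depend on $\sigma$. Fix them, and put $\Gamma_0=\Gamma$. Let $Z_0$ be a point. Given a finite transitive $\Gamma$-set $Z_k$, take $\sigma=\ell^2(Z_k)$. Choose $F$ and an affine action for which the conclusion of Theorem \ref{thm:random} holds for all our weights, and put $Z_{k+1}=Z_k\times V_F$. Then
\[
\ell^2(Z_{k+1})=\ell^2(Z_k)\oplus U.
\]
As $U$ has no invariant vector, $Z_{k+1}$ is transitive. Let $\Gamma_k$ be the stabilisers of a compatible sequence of points of the $Z_k$. The new part of $\ell^2(Z_k)$ is a direct sum of representations $U$ as above, so the two preceding steps give (a) and (b). \qed

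\subsection{Proofs of the corollaries}
For Corollary \ref{cor:manifolds}, take the form $x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$ over $\mathbb Q(\sqrt2)$. The base of the tower has only finitely many eigenvalues in $[0,(n-1)^2/4-\epsilon]$.

For Corollary \ref{cor:graphs}, let $\Lambda_0$ be the Coxeter group $[3,3,3,5]$. It has finite index in $\Orth_B(\cO)$ for a form equivalent to $\langle1,1,1,1,-\frac{1+\sqrt5}2\rangle$ over $\mathbb Q(\sqrt5)$ \cite[\S7]{CLST}, so Theorem \ref{thm:main} applies. Let $v$ be a vertex of $X$, and put
\[
a=|\Stab(v)|^{-1}\sum\{g\in\Lambda_0: gv\text{ is adjacent to }v\}.
\]
This element acts as the adjacency operator on $\Stab(v)$-invariant functions, and as zero on their orthogonal complement. So $\|\lambda(a)\|=\rho(X)$, which is less than $120$ because $\Lambda_0$ is not amenable. Part (b) bounds the new eigenvalues of $X_k=\Gamma_k\backslash X$, and for small $\epsilon$ these graphs are expanders. For large $q$, each nontrivial element of $\Gamma_0$ moves each vertex by at least $4$ in $X$. Hence $X_k$ has the same links as $X$ \cite[\S4]{CLST}. \qed

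\section{Further remarks}\label{sec:remarks}

\subsection{Congruence covers}\label{subsec:congruence}
We recall why congruence covers behave differently when $n\geq4$; the phenomenon goes back to \cite{BLS}. If $t$ is the distance to a hyperplane, then $(\cosh t)^{2-n}$ is a Laplace eigenfunction with eigenvalue $n-2$, and it is square integrable against $(\cosh t)^{n-1}dt$. Fix $k$ walls which are pairwise far apart. The argument of Lemma \ref{lem:collar}, applied to pairs of normals, shows that their images in $\Lambda(q)\backslash\HH^n$ have wide disjoint collars for large $q$. Cutting off the eigenfunction in these collars gives $k$ eigenvalues below $n-2+o(1)$ as $q\to\infty$. Since $k$ is arbitrary, Corollary \ref{cor:manifolds} cannot be obtained from these covers once $\epsilon<(n-3)^2/4$.

\subsection{Open problems}\label{subsec:problems}
Two questions remain.

\medskip\noindent
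{\bf Problem A:} Can the base $\Gamma_0$ in Theorem \ref{thm:main} be chosen independently of $\epsilon$? Our proof needs a base in which the walls have wide collars, and for $n\geq4$ such a base has small eigenvalues of its own.

\medskip\noindent
{\bf Problem B:} Does Theorem \ref{thm:main}(b) hold for all non-elementary word-hyperbolic Coxeter groups, or for all non-elementary cubulated hyperbolic groups?

\end{document}
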